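\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\E}{E}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}

\begin{document}
\title{\bf Optimal Rates for Dynamic Panels with\\ Interactive Effects of Any Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In panel regressions with interactive fixed effects, the rate-optimal methods that tolerate weak factors require strictly exogenous regressors. When past outcomes feed back into the regressors, the best rate known to us without a factor strength condition is $\min(N,T)^{-1/2}$. This paper closes the gap by generating instruments from the regressors' own history and making them exactly orthogonal to that history. When $N$ and $T$ are comparable, the resulting estimator attains the parametric rate $(NT)^{-1/2}$, as does a confidence set with finite-sample coverage. The factors and the feedback are unrestricted, and unit roots are allowed. For $T\le N$, with $R$ factors and regressors whose persistence index is at most $\bar\kappa\ge300$, the minimax rate is exactly $R\log\bar\kappa/T$. For regressors with bounded second moments, the parametric rate is attainable if and only if $N/T$ stays bounded, and the loss otherwise is a power of $\log(N/T)$ between $1/4$ and $1/2$. This loss is caused by feedback: under strict exogeneity we obtain the parametric rate for every shape of panel.
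\end{abstract}

\section{Introduction}

Interactive fixed effects are a standard way to control for unobserved confounders in panel data. The outcome of unit $i$ in period $t$ is modeled as
\begin{equation}\label{model}
y_{it}=x_{it}^\top\beta+\Gamma_{it}+u_{it},\qquad i\le N,\ t\le T,\qquad \rank(\Gamma)\le R .
\end{equation}
In many applications the regressors are only predetermined. They may be lagged outcomes, valuation ratios, or policies adopted in response to past outcomes. At the same time, the researcher cannot verify that every factor in $\Gamma$ is strong enough to be detected. We ask how well $\beta$ can be estimated when both features are present.

The literature has treated the two features separately. Following \citet{Pesaran2006} and \citet{Bai2009}, dynamic models are studied by \citet{ChudikPesaran2015} and \citet{MW2015,MW2017}, under rank or strength conditions on the factors. The fixed-$T$ moment methods of \citet{HNR1988} and \citet{ALS2013} also rest on rank conditions. Without such conditions, least squares and nuclear norm estimators are known to converge at the rate $\min(N,T)^{-1/2}$ \citep{MW2015,MW2018}. On the other side, \citet{Zhu2019} obtains the parametric rate without strong factors, in a model with no feedback whose regressor has its own factor structure. The closest work is \citet{AWZ2022} (hereafter AWZ). They use weights of small operator norm to reach the rate $\min(N,T)^{-1}$ for factors of any strength, which is optimal when $N\asymp T$. Their theory conditions on all the regressors and therefore excludes feedback. To our knowledge, it has remained open whether their rate is attainable with predetermined regressors.

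Three difficulties arise. First, weights computed from the whole regressor matrix are correlated with the errors, as in the biases of \citet{Nickell1981} and \citet{Stambaugh1999}. Second, a persistent regressor is close to a low-rank matrix, so removing estimated factors may also remove the variation that identifies $\beta$. Third, the bias cannot be computed from a model of the feedback, because we assume none. For additive effects and an autoregressive regressor, such a computation is carried out by \citet{LMS2024}.

\subsection{The Estimation Procedure and Contributions}

We borrow the central idea of \citet{LLF2024}, who test predictability in a quantile regression for a single time series. Building on the IVX method of \citet{PM2009}, they generate from a persistent regressor an instrument that is much less persistent. They then use a first-step least squares regression and exact in-sample orthogonality to make the troublesome terms vanish, so that these terms need not be estimated. See \citet{MP2025} for a recent extension of IVX, and \citet{DMST2018} for the related use of predictable weights with adaptively collected data.

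We carry out the first step across units. In each period the regressor is regressed on its own past cross-sections, and the normalized residual is the instrument. This instrument is predetermined and has a small operator norm. Exact orthogonality also makes its cross-product with the regressor a triangular matrix. We show that a low-rank matrix cannot absorb the trace of a triangular matrix without leaving a large remainder. This keeps the instrument relevant after the factors are removed.

The paper makes three contributions.
\begin{enumerate}
\item We attain the parametric rate when $N\asymp T$, with arbitrary feedback, arbitrary factors, and stationary or unit root regressors (Theorem \ref{upper} and Corollary \ref{balanced}).
\item For persistent regressors and $T\le N$, we find the minimax rate up to a constant, including its dependence on the number of factors and on the persistence (Theorems \ref{upper} and \ref{low1}).
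\item For regressors with bounded second moments, we improve on the AWZ rate when $N$ and $T$ have different orders, even under strict exogeneity. We also show that feedback rules out the parametric rate when $N/T\to\infty$ (Theorem \ref{upper}, Proposition \ref{exog} and Theorem \ref{low2}).
\end{enumerate}

Section \ref{secmodel} presents the model, the procedure and the upper bounds. Section \ref{seclow} gives the lower bounds, and Section \ref{secconc} concludes. The supplementary material contains an algorithm for long panels and all proofs.

We write $|\cdot|$ and $|\cdot|_\infty$ for the Euclidean and maximum norms, $\|\cdot\|$ for the operator norm, and $\langle A,B\rangle=\tr(A^\top B)$. The constants $C,c>0$ may change from line to line. They depend only on the numbers $K$, $\mu$ and $c_0$ introduced below. Finally,
\[
\LL=\log(2+N/T).
\]

\section{Statistical Model}\label{secmodel}

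\subsection{Panel Regression with Interactive Effects and Feedback}

There are $K$ regressors, $N\ge4K$, and $R\ge1$ is a known upper bound on the rank of $\Gamma$. Let $X_t=(x_t^1,\dots,x_t^K)$ be the $N\times K$ matrix of regressors in period $t$, and let $X^k=(x_1^k,\dots,x_T^k)$ be the $N\times T$ matrix of regressor $k$. With $b\cdot X=\sum_kb_kX^k$ and $U=(u_1,\dots,u_T)$, model \eqref{model} reads
\[
Y=\beta\cdot X+\Gamma+U .
\]
Apart from its rank, $\Gamma$ is unrestricted. It may be random and may depend on $X$ and $U$.

\begin{assumption}\label{A1}
There is a filtration $(\FF_t)_{t=0}^T$ such that $X_t$ is $\FF_{t-1}$-measurable, $u_t$ is $\FF_t$-measurable, and $\E[\exp(a^\top u_t)\mid\FF_{t-1}]\le\exp(\sigma^2|a|^2/2)$ for all $a\in\mathbb R^N$.
\end{assumption}

This allows any dependence of $X_t$ on the past of all units. It also allows conditional heteroscedasticity and weak cross-sectional dependence. The next assumption says that the regressors receive some new idiosyncratic variation in every period. The number $1/2$ only fixes their units.

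\begin{assumption}\label{A2}
For each $t$ there is a $\sigma$-field $\mathcal G_t$, with respect to which $X_1,\dots,X_{t-1}$ are measurable, such that the rows $x_{it}$ of $X_t$ are independent given $\mathcal G_t$, and
\[
\operatorname{Var}(x_{it}\mid\mathcal G_t)\succeq\tfrac12I_K,\qquad
\E\big[\,|x_{it}-\E(x_{it}\mid\mathcal G_t)|^4\mid\mathcal G_t\big]\le\mu .
\]
\end{assumption}

The conditional mean of $X_t$ is arbitrary. For the lagged outcome $x_{it}=y_{i,t-1}$, the new variation is supplied by $u_{i,t-1}$. We measure persistence by the observable index
\begin{equation}\label{kappa}
\kappa=\frac{R\,M}{\min(N,T)\sqrt{\max(N,T)}},\qquad M=\sum_{k=1}^K\|X^k\| .
\end{equation}

\begin{remark}\label{remkappa}
Let $R$ be fixed and $\bar v=(NT)^{-1}\sum_{i,t}\E|x_{it}|^2$. Bounding the operator norm by the Frobenius norm gives $\kappa=O_p\big(\{\bar v/\min(N,T)\}^{1/2}\big)$. Bounded second moments therefore give $\kappa=O_p(\min(N,T)^{-1/2})$. Unit root and local-to-unity regressors without drift have $\bar v=O(T)$, so $\kappa=O_p(1)$ when $T=O(N)$. If $\bar v$ grows polynomially in $T$, then $\log(2+\kappa)=O_p(\log T)$.
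\end{remark}

\subsection{The Estimator and Its Theory}

\subsubsection{A Two-step Construction of the IV Estimator}

Divide the periods into $B$ consecutive blocks of length $\lfloor N/(2K)\rfloor$, the last possibly shorter. Then $B\le5K\max(1,T/N)$. For an $N\times T$ matrix $V$, let $V_{[j]}$ consist of its columns in block $j$.

\begin{description}
\item[Step 1:] For each $k$ and $t$, regress $x_t^k$ by least squares, across the $N$ units, on the other columns of $X_t$ and on all columns of $X_s$ for the earlier periods $s$ of the same block. Let $\nu_t^k$ be the norm of the residual. Let $z_t^k$ be the residual divided by $\nu_t^k$, with $z_t^k=0$ if $\nu_t^k=0$. Put $Z^k=(z_1^k,\dots,z_T^k)$.
\end{description}

The instrument $z_t^k$ is $\FF_{t-1}$-measurable, and the columns of $Z^k_{[j]}$ are orthogonal. Hence $\|Z^k_{[j]}\|\le1$ and $\|Z^k\|^2\le B$. Moreover, for every $\delta\in\mathbb R^K$,
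\begin{equation}\label{tri}
(Z^k_{[j]})^\top(\delta\cdot X)_{[j]}\ \text{ is upper triangular with diagonal entries }\delta_k\nu_t^k .
\end{equation}

The second step uses a norm in which the true errors are small. Let $w=T/\LL$, and for a square matrix $F$ let
\[
\DD(F)_{st}=e^{-(t-s)/w}F_{st}\,1(s\le t).
\]
Applied to $Z^\top U$, this operation keeps the valid moments $z_s^\top u_t$ with $s\le t$ and discounts them as an IVX filter does. Define
\begin{equation}\label{norm}
\|V\|_Z=\max_{k\le K}\max\left\{\frac{\|V\|}{\sqrt{N+T}},\ \frac{|\langle Z^k,V\rangle|}{\sqrt T},\ S_k(V)\right\},
\end{equation}
where
\[
S_k(V)=
\begin{cases}
\max_j\big\|\DD\big((Z^k_{[j]})^\top V_{[j]}\big)\big\|\big/\sqrt{w+\LL},& T\le N,\\[3pt]
\|V(Z^k)^\top\|\big/\sqrt T,& T>N .
\end{cases}
\]

\begin{description}
\item[Step 2:] Let $Q(b)=\min_{\rank(G)\le R}\|Y-b\cdot X-G\|_Z$. The estimator $\hat\beta$ is a minimizer of $Q$, or zero if there is none. For $\alpha\in(0,1)$, the confidence set is
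\[
\mathcal C_\alpha=\{b:Q(b)\le\tau_\alpha\},\qquad \tau_\alpha=C_1\sigma\sqrt{\log(2/\alpha)},
\]
where $C_1=C_1(K)$ is the constant in Lemma \ref{noise}.
\end{description}

The estimator uses only $R$. The confidence set also uses the bound $\sigma$ on the noise scale.

\subsubsection{Control the Bias from the Factors}

Suppose that $b$ and $\beta$ both give a small value of $Q$. Then $(b-\beta)\cdot X$ is a matrix of rank at most $2R$ plus a small remainder. By \eqref{tri}, its inner product with $Z^k$ is $(b_k-\beta_k)\sum_t\nu_t^k$, and $\sum_t\nu_t^k$ is at least of order $T\sqrt N$. We must show that the low-rank part cannot account for this inner product. The usual bound, rank times operator norm, fails to do so already for a random walk. The following inequality uses the triangular structure.

\begin{prop}[Trace Inequality]\label{trace}
Let $W=G+F$ be real square matrices with $\rank(G)\le r$ and $\|F\|\le\varrho$, where $\varrho>0$. Put
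\[
H=\tr F+4r\varrho\log(2+\|W\|/\varrho).
\]
(a) If $W$ is triangular with nonnegative diagonal, then $\sum_t\min(W_{tt},2\varrho)\le H$.\\
(b) If the spectral radius of $W$ is at most $2\varrho$, then $\tr W\le H$.
\end{prop}

The size of $W$ enters only through a logarithm. The proof integrates the logarithm of a perturbation determinant, a classical device that also underlies the sensitivity integral of \citet{Bode1945}. It leads to our main result.

\begin{thm}\label{upper}
Under Assumption \ref{A1}, $\Pr(\beta\in\mathcal C_\alpha)\ge1-\alpha$. Suppose that Assumption \ref{A2} also holds, and fix $c_0\ge1$. Then the following statements hold with probability at least $1-\alpha-C/N$.
\begin{enumerate}
\item[(i)] If $T\le c_0N$ and $R\log(2+\kappa)\le cT$, then $\hat\beta\in\mathcal C_\alpha$ and
\[
\sup_{b\in\mathcal C_\alpha}|b-\beta|_\infty\le C\tau_\alpha\,\frac{R\log(2+\kappa)}{T}.
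\]
\item[(ii)] If $\LL^2\le T$ and $\kappa\LL\le c$, then $\hat\beta\in\mathcal C_\alpha$ and
\[
\sup_{b\in\mathcal C_\alpha}|b-\beta|_\infty\le C\tau_\alpha\,R\sqrt{\frac{\log(2+N/T)}{NT}}.
\]
\end{enumerate}
\end{thm}

Combining Theorem \ref{upper} with Remark \ref{remkappa} gives the parametric rate.

\begin{cor}\label{balanced}
Let Assumptions \ref{A1} and \ref{A2} hold with $K,R,\sigma,\mu$ fixed, and let $N,T\to\infty$. Suppose either that $N\asymp T$ and $\bar v=O(T)$, or that $N=O(T)$ and $\bar v=O(1)$. Then $|\hat\beta-\beta|$ and the diameter of $\mathcal C_\alpha$ are $O_p((NT)^{-1/2})$, uniformly over $\Gamma$ and over the feedback.
\end{cor}

\begin{remark}\label{svd}
The inner minimization in Step 2 is not convex, but it can be avoided in case (i). Let $\hat U(b)$ be $Y-b\cdot X$ minus its best rank-$R$ approximation, and minimize
\[
\tilde Q(b)=(N+T)^{-1/2}\max\Big\{\|\hat U(b)\|,\ \max_k|\langle Z^k,\hat U(b)\rangle|/R\Big\}.
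\]
Each evaluation costs one singular value decomposition, as in profiled least squares. We show in the supplement that the minimizer obeys the bound in Theorem \ref{upper}(i). The only properties of the errors used for this rate are $\|U\|=O_p(\sqrt{N+T})$ and $\langle Z^k,U\rangle=O_p(\sqrt T)$. The second holds for any martingale differences whose conditional covariance matrices are bounded.
\end{remark}

\subsubsection{Strictly Exogenous Regressors and Long Panels}

Without feedback, all the moments $z_s^\top u_t$ are valid and the logarithm in Theorem \ref{upper}(ii) disappears. The AWZ rate $\min(N,T)^{-1}$ then improves to $(NT)^{-1/2}$ for every shape of panel, although our tail condition is stronger than theirs. Compressing the cross-section onto the span of exogenous regressors is an idea of \citet{Higgins2021}.

\begin{prop}\label{exog}
Let Assumptions \ref{A1} and \ref{A2} hold, with every $X_t$ being $\FF_0$-measurable. For $T\le N$, replace $S_k(V)$ in \eqref{norm} by $\|(Z^k)^\top V\|/\sqrt T$. Then $\mathcal C_\alpha$ has coverage at least $1-\alpha$. With probability at least $1-\alpha-C/N$, the condition $\kappa\le c$ implies that $\hat\beta\in\mathcal C_\alpha$ and $\sup_{b\in\mathcal C_\alpha}|b-\beta|_\infty\le C\tau_\alpha R/\sqrt{NT}$.
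\end{prop}

Theorem \ref{upper} does not cover persistent regressors when $T$ is much larger than $N$. For one regressor, this case is handled by the further orthogonality restrictions in Appendix \ref{appA}. They use an upper bound $\bar\kappa$ on $\kappa$.

\begin{prop}\label{long}
Let Assumptions \ref{A1} and \ref{A2} hold with $K=1$, $T>N$ and $R\log(2+\bar\kappa)\le cN$. Use the instrument of Appendix \ref{appA} in Step 2. Then $\mathcal C_\alpha$ has coverage at least $1-\alpha$. With probability at least $1-\alpha-C/N$, the condition $\kappa\le\bar\kappa$ implies that $\hat\beta\in\mathcal C_\alpha$ and $\sup_{b\in\mathcal C_\alpha}|b-\beta|\le C\tau_\alpha R\log(2+\bar\kappa)/\sqrt{NT}$.
\end{prop}

\section{Lower Bounds and the Cost of Feedback}\label{seclow}

In this section, a model is a joint law of $(X,\Gamma,U)$ together with a value of $\beta$, such that Assumptions \ref{A1} and \ref{A2} hold with $K=1$, $\sigma=1$ and $\mu=3$. An estimator $\tilde\beta$ is any measurable function of $(X,Y)$.

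\begin{thm}\label{low1}
Let $\bar\kappa\ge300$ and $R\log\bar\kappa\le T\le N$. There are two models with $\rank(\Gamma)\le R$ and $\Pr(\kappa\le\bar\kappa)\ge0.99$ that give the same law of $(X,Y)$, and whose coefficients differ by at least $R\log\bar\kappa/(8T)$. Consequently, every estimator satisfies
\[
\Pr\left(|\tilde\beta-\beta|\ge\frac{R\log\bar\kappa}{16\,T}\right)\ge\frac12
\]
in one of these models.
\end{thm}

Theorem \ref{upper}(i) is thus sharp simultaneously in $T$, $R$ and $\bar\kappa$. With persistent regressors and unrestricted feedback, $\beta$ need not be point identified, and more units do not help. The construction uses the forward representation of an explosive autoregression, which \citet{PM2013} use to explain an inconsistency of least squares.

The next result shows that some loss remains even for the least persistent regressors.

\begin{thm}\label{low2}
There is an absolute constant $c>0$ with the following property. For all $N\ge4$, $T\ge1$ and every estimator, there is a model with $\rank(\Gamma)\le1$, in which the entries of $X$ are independent standard normal variables, such that
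\[
\Pr\left(|\tilde\beta-\beta|\ge c\,\frac{\{\log(2+N/T)\}^{1/4}}{\sqrt{NT}}\right)\ge\frac13 .
\]
\end{thm}

Corollary \ref{balanced} and Theorem \ref{low2} give a dichotomy for regressors with bounded second moments. As $N,T\to\infty$, uniform $\sqrt{NT}$-consistency is possible if and only if $N=O(T)$. By Proposition \ref{exog}, there is no such restriction under strict exogeneity. Table \ref{rates} collects the results.

\begin{table}[h]
\centering
\caption{Rates with Feedback and a Fixed Number of Unrestricted Factors}\label{rates}
\begin{tabular}{ll|cc}
\hline
Panel & Regressors & Upper bound & Lower bound\\
\hline
$N\asymp T$ & $\bar v=O(T)$ & $(NT)^{-1/2}$ & $(NT)^{-1/2}$\\
$T\le N$ & $\kappa\le\bar\kappa$, $\bar\kappa\ge300$ & $\log\bar\kappa/T$ & $\log\bar\kappa/T$\\
$T\le N$, $\LL^2=o(T)$ & $\bar v=O(1)$ & $\LL^{1/2}(NT)^{-1/2}$ & $\LL^{1/4}(NT)^{-1/2}$\\
$T>N$ & $\bar v=O(1)$ & $(NT)^{-1/2}$ & $(NT)^{-1/2}$\\
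$T>N$, $K=1$ & $\kappa\le\bar\kappa$, $\bar\kappa\ge300$ & $\log\bar\kappa\,(NT)^{-1/2}$ & $(NT)^{-1/2}$\\
\hline
\end{tabular}
\end{table}

\section{Conclusion}\label{secconc}

Instruments built from a regressor's own history, and exactly orthogonal to it, give rate-optimal estimation and inference in dynamic panels with interactive effects of any strength. When $N\asymp T$, neither feedback nor unit roots change the rate. When $N/T$ diverges, feedback costs a logarithmic factor for regressors with bounded second moments, and it limits the accuracy to order $1/T$ for persistent ones.

Some questions remain. The third and fifth rows of Table \ref{rates} leave logarithmic gaps. The dependence on $R$ is shown to be sharp only in the setting of Theorem \ref{low1}. The confidence sets are conservative, and we have not optimized their constants.

\newpage
\begin{center}{\Large\bf Supplementary Material}\end{center}

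Appendix \ref{appA} describes the instrument used in Proposition \ref{long}. Appendix \ref{appB} proves the upper bounds, and Appendix \ref{appC} proves the lower bounds.

\appendix
\section{Algorithm for the Instrument in Long Panels}\label{appA}

Let $K=1$ and $T>N$, and use blocks of length $\lfloor N/4\rfloor$, so that $B\le9T/N$. Put
\[
\varrho_0=\frac{T\sqrt N}{A_0R\log(2+\bar\kappa)},\qquad A_0=2000 .
\]
The algorithm keeps the spectral radius of $W_t=\sum_{s\le t}x_sz_s^\top$ at most $\varrho_0$. Let $\VV_t$ be the real spectral subspace of $W_t$ for its eigenvalues of modulus $\varrho_0$. Start from $W_0=0$ and $\VV_0=\{0\}$, and proceed as follows in period $t$.
\begin{enumerate}
\item If $\dim\VV_{t-1}>N/4$, set $z_t=0$ and go to the next period.
\item Otherwise, let $z_t^0$ be the normalized residual of $x_t$ on $\VV_{t-1}$ and on the earlier instruments of the same block, or zero if the residual vanishes.
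\item For $a\in[0,1]$, the matrix $W_{t-1}+a\,x_t(z_t^0)^\top$ agrees with $W_{t-1}$ on $\VV_{t-1}$. Its remaining eigenvalues are continuous in $a$ and have modulus below $\varrho_0$ at $a=0$. Let $a_t$ be the first $a$ at which one of them has modulus $\varrho_0$, with $a_t=1$ if there is none. Set $z_t=a_tz_t^0$.
\end{enumerate}
The subspaces $\VV_t$ increase, and they do so strictly whenever $a_t<1$. The instruments are predetermined, have norm at most one, and are orthogonal within blocks.

\section{Proofs of the Upper Bounds}\label{appB}

\begin{lemma}\label{relevance}
Let Assumption \ref{A2} hold, and let $\mathcal S_t$ be $\mathcal G_t$-measurable subspaces of dimension at most $N/2-K$. Call period $t$ good if every column of $X_t$ has distance at least $\sqrt N/3$ from the span of $\mathcal S_t$ and the other columns. With probability at least $1-C/N$, at least $3T/4$ periods are good.
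\end{lemma}

\begin{proof}[Proof of Lemma \ref{relevance}]
Condition on $\mathcal G_t$, and let $\Xi=X_t-\E(X_t\mid\mathcal G_t)$. Let $P$ project onto the orthogonal complement of $\mathcal S_t$ and the columns of $\E(X_t\mid\mathcal G_t)$, so that $\tr P\ge N/2$. If $a\in\mathbb R^K$ has a coordinate equal to one, then
\[
\operatorname{dist}(X_ta,\mathcal S_t)^2\ge|P\Xi a|^2\ge\lambda_{\min}(\Xi^\top P\Xi).
\]
The mean of $\Xi^\top P\Xi$ is $\sum_iP_{ii}\operatorname{Var}(x_{it}\mid\mathcal G_t)\succeq(N/4)I_K$. By independence of the rows, each entry has variance at most $2\mu\sum_{i,j}P_{ij}^2\le2\mu N$. Chebyshev's inequality shows that $\lambda_{\min}<N/9$ has probability at most $C/N$. Markov's inequality for the number of bad periods completes the proof.
\end{proof}

In Step 1, the earlier regressors of a block span at most $N/2-K$ dimensions. Hence, with probability at least $1-C/N$,
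\begin{equation}\label{good}
\min_k\nu_t^k\ge\sqrt N/3\quad\text{for at least $3T/4$ periods }t .
\end{equation}

\begin{lemma}\label{noise}
Under Assumption \ref{A1}, there is $C_1=C_1(K)$ such that $\|U\|_Z\le C_1\sigma\sqrt{\log(2/\alpha)}$ with probability at least $1-\alpha$. The same holds in the settings of Propositions \ref{exog} and \ref{long}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{noise}]
Let $a_t$ be $\FF_{t-1}$-measurable vectors with $\sum_t|a_t|^2\le v$ for a constant $v$. The exponential supermartingale gives $\Pr(\sum_ta_t^\top u_t>\sigma\sqrt{2v\xi})\le e^{-\xi}$ for $\xi>0$. Taking $a_t=\pm z_t^k$ and $v=T$ bounds $|\langle Z^k,U\rangle|$.

Next, let $F$ be a $d_1\times d_2$ matrix such that $p^\top Fq$ is a sum of this form for all unit vectors $p,q$. A union bound over $1/4$-nets of sizes at most $9^{d_1}$ and $9^{d_2}$ gives
\begin{equation}\label{net}
\|F\|\le C\sigma\sqrt{v(d_1+d_2+\xi)}\quad\text{with probability at least }1-e^{-\xi}.
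\end{equation}
We drop the index $k$ and apply \eqref{net} to each remaining term.

For $F=U$, take $a_t=q_tp$ and $v=1$. For $F=UZ^\top$ with $T>N$, take $a_t=(z_t^\top q)p$, with $v=B\le CT/N$ and $d_1=d_2=N$. For $F=Z^\top U$ with $T\le N$ and $Z$ being $\FF_0$-measurable, take $a_t=q_tZp$, with $v=B\le C$ and $d_1=d_2=T$.

It remains to treat $\DD(Z_{[j]}^\top U_{[j]})$ for $T\le N$, where $\LL>1$ and $B\le5K$. Cut block $j$ into at most $\LL+1$ consecutive pieces of length $\lceil w\rceil\le w+\LL$, the last possibly shorter. For the submatrix with rows in piece $l$ and columns in piece $l'\ge l$, take
\[
a_t=q_t\sum_{s\le t}e^{-(t-s)/w}p_sz_s ,
\]
where $s$ ranges over piece $l$. This vector is $\FF_{t-1}$-measurable, and orthogonality of the $z_s$ allows $v=e^{2-2(l'-l)}$. By \eqref{net} and a union bound, with probability at least $1-e^{-\xi}$ all these submatrices have norm at most $C\sigma e^{-(l'-l)}\sqrt{w+\LL+\xi}$. Summing over the block diagonals $l'-l=0,1,\dots$ bounds the whole matrix by $C\sigma\sqrt{w+\LL+\xi}$. Finally, take $\xi=\log(C/\alpha)$ and a union bound over the terms of \eqref{norm}.
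\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}]
Let $\zeta=e^{\mathrm i\theta}/(2\varrho)$. Then $\|(I+\zeta F)^{-1}\|\le2$. The matrix $\zeta(I+\zeta F)^{-1}G$ has rank at most $r$ and norm at most $\|G\|/\varrho\le1+\|W\|/\varrho$. Therefore
\begin{equation}\label{det}
\log|\det(I+\zeta W)|-\log|\det(I+\zeta F)|\le r\log(2+\|W\|/\varrho).
\end{equation}
We average \eqref{det} against the probability density $(1+\cos\theta)/(2\pi)$. Define
\[
g(a)=\frac1{2\pi}\int_0^{2\pi}(1+\cos\theta)\log|1+ae^{\mathrm i\theta}|\,d\theta .
\]
The series of the logarithm gives $g(a)=\operatorname{Re}(a)/2$ for $|a|\le1$. For real $a>1$, factoring out $a$ gives $g(a)=\log a+1/(2a)\ge1/2$. All eigenvalues of $F$ have modulus at most $\varrho$, so the averaged inequality is
\[
\sum_t g\!\left(\frac{\lambda_t(W)}{2\varrho}\right)-\frac{\tr F}{4\varrho}\le r\log(2+\|W\|/\varrho),
\]
where the $\lambda_t(W)$ are the eigenvalues of $W$. In case (a) the sum is at least $\sum_t\min(W_{tt},2\varrho)/(4\varrho)$. In case (b) it equals $\tr W/(4\varrho)$.
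\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Since $Q(\beta)\le\|U\|_Z$, coverage follows from Lemma \ref{noise}. The rest of the proof is deterministic. Assume \eqref{good}, let $\tau>0$ satisfy $\tau\ge\|U\|_Z$, and let $b\ne\beta$ satisfy $Q(b)\le\tau$. We prove the bounds with $\tau$ in place of $\tau_\alpha$. They show that $\{Q\le\tau\}$ is bounded. Since $Q$ is continuous, it then has a minimizer, which lies in this set.

Put $d=|b-\beta|_\infty$. Choose $k$ and $\delta=\pm(b-\beta)$ with $\delta_k=d$, and drop the index $k$. Subtracting the decompositions of $Y$ at $b$ and at $\beta$ gives
\begin{equation}\label{dec}
\delta\cdot X=G+V,\qquad \rank(G)\le2R,\qquad\|V\|_Z\le2\tau .
\end{equation}
Let $W_j=Z_{[j]}^\top(\delta\cdot X)_{[j]}$ and $F_j=Z_{[j]}^\top V_{[j]}$. Then $W_j-F_j$ has rank at most $2R$, $\|W_j\|\le dM$, and $\|F_j\|\le\|V\|$. By \eqref{tri} and \eqref{good},
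\begin{equation}\label{sums}
\sum_j\tr W_j=d\sum_t\nu_t\ge\frac{dT\sqrt N}{4},\qquad \sum_j\tr F_j=\langle Z,V\rangle .
\end{equation}

\emph{Part (i).} From \eqref{dec} we use only the rank bound and
\begin{equation}\label{weak}
\|V\|\le2\tau\sqrt{N+T},\qquad|\langle Z,V\rangle|\le2R\tau\sqrt{N+T}.
\end{equation}
Let $\Lambda=\log(2+\kappa)$. Since $B\le5Kc_0$, we can fix a constant $A\ge1$ with $16B(1+\log A)/A\le1/8$. Take $c\le1/A$, and put
\[
\varrho=\frac{dT\sqrt N}{AR\Lambda},\qquad\text{so that }\varrho\ge d\sqrt N .
\]
If $\varrho<\|V\|$, then \eqref{weak} gives $d\le C\tau R\Lambda/T$, as required. Otherwise, apply Proposition \ref{trace}(a) to each $W_j$ and sum over blocks. Every good period contributes at least $d\sqrt N/3$ on the left, so
\[
\frac{dT\sqrt N}{4}\le\langle Z,V\rangle+8RB\varrho\log(2+dM/\varrho).
\]
The denominator in \eqref{kappa} is at most $T\sqrt N$, so $dM/\varrho\le A\Lambda\kappa$. Because $\Lambda>1/2$,
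\begin{equation}\label{logs}
\log(2+A\Lambda\kappa)\le\Lambda+\log A+\log(1+\Lambda)\le2\Lambda(1+\log A).
\end{equation}
The last term of the preceding inequality is therefore at most $dT\sqrt N/8$. By \eqref{weak}, $d\le C\tau R/T\le C\tau R\Lambda/T$.

\emph{Part (ii), $T>N$.} Let $W=(\delta\cdot X)Z^\top$ and $F=VZ^\top$. Both $|\tr F|$ and $\|F\|$ are at most $2\tau\sqrt T$, and $W-F$ has rank at most $2R$. Hence
\begin{equation}\label{easy}
\frac{dT\sqrt N}{4}\le\tr W\le\tr F+2R(\|W\|+\|F\|)\le6R\tau\sqrt T+2RdM\sqrt B .
\end{equation}
We have $RM\sqrt B\le C\kappa T\sqrt N$. For small $c$, the last term of \eqref{easy} is at most $dT\sqrt N/8$. It follows that $d\le48R\tau/\sqrt{NT}$.

\emph{Part (ii), $T\le N$.} Fix a block $j$ and let $D=\operatorname{diag}(e^{t/w})$, with $t$ ranging over the block. Since $W_j$ is upper triangular, $DW_jD^{-1}=\DD(W_j)$. The matrix polynomial with entries $\zeta^{t-s}(W_j)_{st}$ is unitarily similar to $W_j$ when $|\zeta|=1$. The maximum principle therefore gives $\|\DD(W_j)\|\le\|W_j\|\le dM$.

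The matrix $J=\DD(F_j)-DF_jD^{-1}$ is strictly lower triangular, and
\[
J=D(W_j-F_j)D^{-1}+\{\DD(F_j)-\DD(W_j)\}.
\]
The first term has rank at most $2R$. The second has trace $\tr F_j-\tr W_j$ and norm at most
\[
\varrho=dM+2\tau\sqrt{w+\LL}.
\]
Also $\|D\|\|D^{-1}\|\le e^{T/w}=e^{\LL}$. Using $N/T\le e^{\LL}$ and $2\LL\le e^{\LL}$, we obtain
\[
\frac{\|J\|}{\varrho}\le1+e^{\LL}\,\frac{2\tau\sqrt{2N}}{2\tau\sqrt w}\le1+e^{2\LL}.
\]
As $e^{\LL}\ge3$, this gives $\log(2+\|J\|/\varrho)\le3\LL$. Proposition \ref{trace}(a), applied to $J$, yields $0\le\tr F_j-\tr W_j+24R\varrho\LL$. Sum over blocks and use \eqref{sums} together with $RM=\kappa T\sqrt N$:
\[
\frac{dT\sqrt N}{4}\le2\tau\sqrt T+24B\,\kappa\LL\,dT\sqrt N+48BR\tau\LL\sqrt{w+\LL}.
\]
Here $B\le5K$, so the middle term is at most $dT\sqrt N/8$ for small $c$. The condition $\LL^2\le T$ gives $\LL\sqrt{w+\LL}\le\sqrt{2\LL T}$. Hence $d\le C\tau R\sqrt{\LL/(NT)}$.
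\end{proof}

\begin{proof}[Proof of the claim in Remark \ref{svd}]
By optimality of the truncated singular value decomposition, $\|\hat U(\beta)\|\le\|U\|$. The matrix $\hat U(\beta)-U$ has rank at most $2R$ and norm at most $2\|U\|$. Thus
\[
|\langle Z^k,\hat U(\beta)\rangle|\le|\langle Z^k,U\rangle|+4R\sqrt B\,\|U\|,
\]
and $\tilde Q(\beta)\le\tau:=C(\|U\|+\max_k|\langle Z^k,U\rangle|)/\sqrt{N+T}$. If $\tilde Q(b)\le\tau$, then $(b-\beta)\cdot X$ is the sum of a matrix of rank at most $2R$ and $V=\hat U(\beta)-\hat U(b)$. This $V$ satisfies \eqref{weak} for every $k$, so the proof of part (i) applies. After doubling $\tau$, it also covers any $b$ that minimizes $\tilde Q$ up to a factor of two.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exog}]
Coverage follows from Lemma \ref{noise}. For $T>N$, the bound follows from \eqref{easy}. For $T\le N$, start from \eqref{dec} and take $W=Z^\top(\delta\cdot X)$ and $F=Z^\top V$. The modified norm gives $|\tr F|\le2\tau\sqrt T$ and $\|F\|\le2\tau\sqrt T$. Hence \eqref{easy} holds again, with $RM\sqrt B\le C\kappa T\sqrt N$, and the conclusion is the same.
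\end{proof}

\begin{proof}[Proof of Proposition \ref{long}]
Coverage follows from Lemma \ref{noise}. Apply Lemma \ref{relevance} with $\mathcal S_t$ equal to the space projected out in item 2 of the algorithm, and with $\mathcal S_t=\{0\}$ if item 1 applies. Work on the resulting event, and take $\tau$, $b$ and $d$ as in \eqref{dec}.

Let $W=W_T=XZ^\top$ and $F=VZ^\top$. Then $dW-F$ has rank at most $2R$, and both $|\tr F|$ and $\|F\|$ are at most $2\tau\sqrt T$. Put $\Lambda=\log(2+\bar\kappa)$. Since $\|W\|\le3\|X\|\sqrt{T/N}$, we have $\|W\|/\varrho_0\le3A_0\Lambda\bar\kappa$. As in \eqref{logs},
\[
\log(2+\|W\|/\varrho_0)\le2\Lambda\{1+\log(3A_0)\}\le20\Lambda .
\]
Let $q=\dim\VV_T$, and suppose first that $q\le N/4$. At most $T/4$ periods have $a_t<1$, so at least $T/2$ good periods have $a_t=1$. Every $z_t^\top x_t$ is nonnegative, and hence $\tr W\ge T\sqrt N/6$. Proposition \ref{trace}(b), applied to $dW$ with $\varrho=d\varrho_0+2\tau\sqrt T$, gives
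\[
\frac{dT\sqrt N}{6}\le2\tau\sqrt T+160R\Lambda\big(d\varrho_0+2\tau\sqrt T\big).
\]
Since $160R\Lambda\varrho_0\le T\sqrt N/12$, it follows that $d\le C\tau R\Lambda/\sqrt{NT}$.

Now suppose that $q>N/4$. The matrix $dW$ has $q$ eigenvalues of modulus $d\varrho_0$, and all but $2R$ of its singular values are at most $\|F\|$. By Weyl's inequality, the product of the $q$ largest eigenvalue moduli is at most the product of the $q$ largest singular values. Thus
\[
(d\varrho_0)^q\le(d\|W\|)^{2R}(2\tau\sqrt T)^{q-2R}.
\]
When $R\Lambda\le cN$ with $c$ small, this gives
\[
d\varrho_0\le2\tau\sqrt T\exp\{40R\Lambda/(q-2R)\}\le4\tau\sqrt T .
\]
Again $d\le C\tau R\Lambda/\sqrt{NT}$.
\end{proof}

\section{Proofs of the Lower Bounds}\label{appC}

In both constructions the units are independent and identically distributed. We describe one unit and omit the index $i$. The idea is that a variable which is unpredictable from the observed past becomes predictable once a suitable loading is added to the information set.

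\begin{proof}[Proof of Theorem \ref{low1}]
Let $h=\lceil T/R\rceil\le2T/R$, and divide the periods into at most $R$ episodes of length at most $h$. Put
\[
L=\log(\bar\kappa/17),\qquad\rho=e^{L/h},\qquad\gamma=\frac{\rho^2-1}{\rho^2+1}=\tanh(L/h).
\]
We have $\frac12\log\bar\kappa\le L\le h$. Therefore $\gamma\ge L/(2h)\ge R\log\bar\kappa/(8T)$.

The episodes are independent, and time restarts at one in each. Within an episode, let $(e_s,u_s)_{s\ge1}$ be independent standard normal variables, and set
\[
y_t=u_t,\qquad x_t=\sum_{s\le t}\rho^{t-s}e_s+\sum_{s<t}\rho^{t-s}u_s .
\]
Thus $x_1=e_1$ and $x_t=\rho(x_{t-1}+y_{t-1})+e_t$. With $\FF_{t-1}$ generated by the current regressors and all past observations, this is a model with $\beta=0$ and $\Gamma=0$.

For the second model, keep the same data and define the loading of the episode by $\lambda=\sum_{s\ge1}\rho^{-s}(e_s+u_s)$. Add all loadings to $\FF_0$, and call the enlarged filtration $\FF'_t$. The variable
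\[
\rho^t\lambda-x_t=u_t+\sum_{s>t}\rho^{t-s}(e_s+u_s)
\]
is independent of $(e_s)_{s\le t}$ and $(u_s)_{s<t}$. It has variance $1+2/(\rho^2-1)=1/\gamma$, and its covariance with $u_t$ is one. Gaussian regression gives $\E(u_t\mid\FF'_{t-1})=\gamma(\rho^t\lambda-x_t)$, that is,
\[
y_t=-\gamma x_t+\gamma\rho^t\lambda+u'_t,\qquad u'_t\mid\FF'_{t-1}\sim N(0,1-\gamma).
\]
This is a model with $\beta=-\gamma$ and one factor per episode, so $\rank(\Gamma)\le R$. Assumption \ref{A2} holds in both models with $\mathcal G_t$ generated by the past observations.

It remains to bound $\kappa$. The covariance matrix of a row of $X$ is block diagonal, and each block has trace at most $2h^2e^{2L}$. An $N\times T$ standard Gaussian matrix with $T\le N$ has norm at most $6\sqrt N$ with probability at least $0.99$. On that event,
\[
\kappa=\frac{R\|X\|}{T\sqrt N}\le6\sqrt2\,\frac{Rh}{T}\,e^L\le17e^L=\bar\kappa .
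\]
The two models give the same law of the data, and no number is at distance less than $\gamma/2$ from both $0$ and $-\gamma$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{low2}]
Let $P_0$ be the law under which all entries of $X$ and $Y$ are independent standard normal, so that $\beta=0$ and $\Gamma=0$. Put $b=c_1\LL^{1/4}/\sqrt{NT}$ for a small absolute constant $c_1$. It suffices to find a mixture $P_1$ of models with $\beta=b$ whose total variation distance from $P_0$ is at most $1/3$. Every estimator then errs by at least $b/2$ with probability at least $1/3$ in one of the models.

If $T>N$, take $Y=bX+U$ with $X$ and $U$ independent and standard normal. The Kullback--Leibler divergence is $NTb^2/2$, and Pinsker's inequality finishes the proof. From now on, let $T\le N$.

\emph{Construction.} Let $\vartheta=\LL/(8T)$, and fix signs $\varepsilon_1,\dots,\varepsilon_T$. Define, backwards in $t$,
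\[
l_t=-\varepsilon_t\sqrt b\,e^{-\vartheta t},\quad
v_t=1+l_t^2+\sum_{s>t}(k_s^2+l_s^2),\quad
k_t=\varepsilon_t\sqrt b\,e^{\vartheta t}v_t,\quad f_t=\frac{l_t}{v_t}.
\]
Then $f_tk_t=-b$, and $v_t$ does not depend on the signs. Since $\LL\le e^{\LL}\le3N/T$,
\[
5Tb\,e^{2\vartheta T}=5c_1\sqrt{T/N}\,(\LL e^{\LL})^{1/4}\le5\sqrt3\,c_1\le1 .
\]
Backward induction therefore gives $1\le v_t\le2$.

Let $x_t$, $u_t$ and $\xi$ be independent standard normal variables, and set
\[
m_t=\sum_{s<t}(k_sx_s+l_su_s),\qquad y_t=f_tm_t+u_t,\qquad\lambda=m_{T+1}+\xi .
\]
Let $\FF_{t-1}$ be generated by the loadings $\lambda$, the current regressors and all past observations. The variable $\lambda-m_t-k_tx_t$ is independent of $(x_s)_{s\le t}$ and $(u_s)_{s<t}$. It has variance $v_t$, and its covariance with $u_t$ is $l_t$. Hence $\E(u_t\mid\FF_{t-1})=f_t(\lambda-m_t-k_tx_t)$, and
\[
y_t=b\,x_t+\lambda f_t+u'_t,\qquad u'_t\mid\FF_{t-1}\sim N(0,1-l_t^2/v_t).
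\]
This is a model with $\beta=b$, one factor, and standard normal $X$. Let $P_1$ be the mixture of its laws over uniformly distributed signs.

\emph{Reduction to a sequence model.} Substituting $u_t=y_t-f_tm_t$ gives
\[
m_{t+1}=(1-l_tf_t)m_t+k_tx_t+l_ty_t .
\]
The coefficients of $x_s$ and $y_s$ in $f_tm_t$ are therefore $f_t\pi_{st}k_s$ and $f_t\pi_{st}l_s$, where $\pi_{st}=\prod_{s<r<t}(1-l_r^2/v_r)\in[0,1]$. Each coefficient is $\varepsilon_s\varepsilon_t$ times a number that does not depend on the signs. The sum of their squares is at most $5b^2e^{-2\vartheta(t-s)}$.

Now stack the units. Let $D_t$ be the matrix with columns $x_s,y_s$ for $s<t$, and let $\theta_t$ be the vector of the coefficients above. Then $y_t=D_t\theta_t+u_t$ with $u_t\sim N(0,I_N)$, and $P_0$ corresponds to $\theta_t=0$. Consider the experiment that reveals independent vectors
\[
\omega_t\sim N\big(\theta_t,(16N)^{-1}I\big),\qquad t\le T,
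\]
and let $\Pi_0$ and $\Pi_1$ be its null and mixture laws. From the $\omega_t$ we can simulate the panel. In period $t$, draw $x_t\sim N(0,I_N)$ and set
\[
y_t=D_t\omega_t+N\big(0,\,I_N-D_tD_t^\top/(16N)\big),
\]
aborting if $\|D_t\|^2>16N$. Under either hypothesis, this reproduces the law of the data on the event $\mathcal E=\{\|D_T\|^2\le16N\}$. Under $P_0$, the matrix $D_T$ is standard Gaussian with at most $2N$ columns, so $P_0(\mathcal E^c)\le e^{-N}$. For any event $\mathcal A$,
\begin{equation}\label{tv}
P_0(\mathcal A)-P_1(\mathcal A)\le P_0(\mathcal A\cap\mathcal E)-P_1(\mathcal A\cap\mathcal E)+e^{-N}\le\operatorname{TV}(\Pi_0,\Pi_1)+e^{-N}.
\end{equation}

\emph{The second moment.} We use the $\chi^2$ method of \citet{IS2003}. Let $\varepsilon'$ be an independent copy of the signs, with coefficients $\theta'_t$, and let $\eta_t=\varepsilon_t\varepsilon'_t$. Then
\[
1+\chi^2(\Pi_1,\Pi_0)=\E\exp\Big(16N\sum_t\theta_t^\top\theta'_t\Big)=\E\exp\Big(\sum_{s<t}A_{st}\eta_s\eta_t\Big),
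\]
where $0\le A_{st}\le80Nb^2e^{-2\vartheta(t-s)}$. Hence
\[
\sum_{s<t}A_{st}^2\le6400N^2b^4\,\frac{T}{4\vartheta}=12800\,c_1^4 .
\]
For independent signs, $\E\exp(\sum_{s<t}A_{st}\eta_s\eta_t)\le\exp(C\sum_{s<t}A_{st}^2)$ whenever $\sum_{s<t}A_{st}^2$ is below an absolute constant \citep[Section 6.2]{V2018}. For small $c_1$, we obtain $\chi^2(\Pi_1,\Pi_0)\le0.01$ and thus $\operatorname{TV}(\Pi_0,\Pi_1)\le0.1$. Since $N\ge4$, \eqref{tv} gives $\operatorname{TV}(P_0,P_1)\le1/3$.
\end{proof}

\end{document}
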